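\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\renewcommand{\labelenumi}{\textup{(\arabic{enumi})}}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\GG}{\mathbb G}
\newcommand{\sA}{\mathcal A}
\newcommand{\sC}{\mathcal C}
\newcommand{\sK}{\mathcal K}
\newcommand{\sL}{\mathcal L}
\newcommand{\sO}{\mathcal O}
\newcommand{\sZ}{\mathcal Z}
\newcommand{\bM}{\overline M}
\newcommand{\bT}{\overline T}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Pic}{Pic}
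\DeclareMathOperator{\Min}{Min}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\av}{av}

\begin{document}
\title{The perfect compactification of $A_g$ as a moduli space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Shepherd-Barron proved that the perfect compactification $A_g^P$ is the canonical model of $A_g$ when $g\ge 12$ \cite{SB1,AS}. In \cite{SB2} he found the exceptional locus of the nef class $12H_g-D_g$, and discussed what a modular interpretation of the minimal model program for $A_g^P$ would require. Behind this lies the question of whether $A_g^P$ itself has such an interpretation. The introduction to \cite{SB1} traces the question of its geometric meaning to Namikawa, and finds no grounds for expecting it to be a moduli space.

We show that, over $\C$, it is one. It is the good moduli space of those Calabi--Yau degenerations of principally polarized abelian varieties that are semistable, where semistability means K-semistability with ties broken by the next term of the weight polynomial. No cone decomposition enters the definition. The perfect cones come out of the Hilbert--Mumford criterion.

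We use the notation of \cite{SB2}, and the base is $\C$ throughout. Thus $\sA_g$ is the stack of principally polarized abelian $g$-folds, $A_g$ is its coarse space, $H_g$ is the bundle of weight $1$ modular forms and $D_g$ is the boundary of the stack $\sA_g^P$. Both $H_g$ and $D_g$ are regarded as $\Q$-line bundles on $A_g^P$ and its level covers.

Let $\sC_g$ be the stack of triples $(\pi:X\to S,L,\theta)$ of the following kind.
\begin{enumerate}
\item[(a)] $\pi$ is flat and projective. Its geometric fibres are connected, Gorenstein and semi-log canonical (slc) of dimension $g$, and $\omega_{X/S}$ is pulled back from $S$.
\item[(b)] $L$ is a coherent sheaf that is invertible outside a closed set of codimension at least $2$ in every fibre. It and all its reflexive powers $L^{[n]}$ are flat over $S$ with $S_2$ fibres, some positive power is invertible and ample, and $\chi(L^{[n]})=n^g$ on the fibres.
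\item[(c)] $\theta$ is a generator of $\pi_*L$.
\end{enumerate}
By Kodaira vanishing for slc varieties \cite{F1}, for $n\ge1$ the sheaf $L^{[n]}$ has no higher cohomology on the fibres. So $\pi_*L^{[n]}$ is locally free of rank $n^g$ and commutes with base change. Conditions (a) and (b) define a locally closed substack of the stack of Koll\'ar families of polarizing $\Q$-line bundles \cite{AH}. Hence $\sC_g$ is algebraic and locally of finite type, with affine diagonal.

The open substack of $\sC_g$ where $X$ is a torsor under an abelian scheme is $\sA_g$; see \cite{A} or \cite[\S2]{SB2}. Let $\sK_g$ be the normalization of the closure of $\sA_g$ in $\sC_g$.

By \cite{KM}, for a family over a noetherian base there are classes $\beta_i\in\Pic(S)\otimes\Q$ such that
$$\det\pi_*L^{[n]}=n^{g+1}\beta_0+n^g\beta_1+n^{g-1}\beta_2+\cdots$$
for all sufficiently divisible $n$. Similarly, take a test configuration \cite{D} for some invertible power of $L$ on a single fibre $X$. Complete it trivially at infinity to $\pi:\sZ\to\PP^1$, and let $\sL$ be the $\Q$-line bundle on $\sZ$ that extends $L$. Then
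$$\deg\pi_*\sL^{n}=b_0n^{g+1}+b_1n^g+b_2n^{g-1}+\cdots.$$

\begin{definition}\label{def}
$(X,L)$ is \emph{semistable} if every test configuration has $b_1\le0$, and every test configuration with $b_1=0$ has $b_2\le0$.
\end{definition}

Since the Hilbert polynomial is $n^g$, the number $-b_1$ is a positive multiple of the Donaldson--Futaki invariant. So the first condition is K-semistability, and it holds for every point of $\sC_g$ \cite{O1}. It is the second condition that makes a selection.

\begin{theorem}[= Theorem \ref{main}]\label{intro}\leavevmode
\begin{enumerate}
\item The semistable points of $\sK_g$ form an open substack $\sK_g^{ss}$ of finite type that contains $\sA_g$.
\item The morphism $\sA_g\to A_g$ extends to a good moduli space $p:\sK_g^{ss}\to A_g^P$.
\item $p^*H_g=-2\beta_1$ and $p^*D_g=12\beta_2$.
\item Suppose that $y\in A_g^P$ lies in the stratum defined by the minimal vectors $\pm v_1,\ldots,\pm v_k$ of a positive definite quadratic form. Then the closed point of $p^{-1}(y)$ is a degenerate abelian variety whose paving of $\R^g$ is cut out by the hyperplanes $v_i=j$, for $j\in\Z$.
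\end{enumerate}
\end{theorem}

Good moduli spaces are meant in Alper's sense \cite{Al}: $p_*$ is exact on quasi-coherent sheaves and $p_*\sO=\sO$. In particular, $p$ is surjective, it is universal for morphisms to algebraic spaces, and two points have the same image exactly when their closures meet.

The link with quadratic forms is Theorem \ref{HM}. Every point of $\sK_g$ is the special fibre of one of Mumford's degenerations, and so is described by a periodic paving of $\R^g$. \emph{It is semistable if and only if the primitive normals to the walls of the paving are minimal vectors of one positive definite quadratic form.}

The closest earlier result is Alexeev's \cite{A}, which builds on \cite{N,AN}. He asks that $(X,\epsilon\Theta)$ be slc, where $\Theta$ is the divisor of $\theta$, and the normalization of the closure of $A_g$ is then the \emph{second} Voronoi compactification. Olsson \cite{Ol} and Nakamura \cite{Na} give other approaches that are based on the second Voronoi decomposition. For general Calabi--Yau varieties see \cite{KX,O2}, and for good moduli spaces of Calabi--Yau surface pairs see \cite{BL}.

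Several ideas in the proof are borrowed. The invariant $b_2$ is one of the higher Futaki invariants \cite{DZ}. The description of test configurations by convex functions is Donaldson's \cite{D}, and the expression of $b_1$ by discrepancies is Odaka's \cite{O1}. That semistable limits should extremize a height is the principle used in \cite{WX}. Degenerations attached to periodic hyperplane arrangements are studied in \cite{EGS} in the case of regular matroids.

As in \cite{A}, our statement concerns the normalization of the main component, and we do not determine whether normalizing separates any points. Also, $\sK_g^{ss}$ is in general not a Deligne--Mumford stack, and we do not claim that its universal family descends to $\sA_g^P$.

\section{Two examples and a remark}

Let $h$ be the function on $\R$ that equals $x^2/2$ at the integers and is affine between them. A degenerating family of abelian varieties has a monodromy form $q$, and we shall see that its limits are given by convex piecewise affine functions $\phi$ such that $\phi-q/2$ is periodic.

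Take $g=2$ and $q=4(x_1^2+x_2^2)$. Two such functions are
$$4h(x_1)+4h(x_2)\quad\text{and}\quad 2h(x_1+x_2)+2h(x_1-x_2).$$
Both limits lie in $\sK_2$ and both are K-semistable. The first is semistable. The second is not, since the identity $Q(x_1+x_2)+Q(x_1-x_2)=2Q(x_1)+2Q(x_2)$ prevents $x_1\pm x_2$ from both being minimal vectors of a form $Q$.

Now take $g=4$ and the point of $A_4^P$ defined by the perfect form $D_4$. The paving in Theorem \ref{intro}(4) consists of the alcoves of the affine Weyl group. Modulo $\Z^4$ there are $48$ alcoves, and $3$ vertices that are not lattice points. So the corresponding variety has $48$ components, and there are three points where $L$ is not invertible. It is not one of Alexeev's pairs. By Proposition \ref{local} the identity component of its stabilizer is $\GG_m^3$.

Finally, the constant $12$ is visible in terms of test configurations. Degenerate a product $E\times B$ by letting the elliptic curve $E$ acquire a cusp. Then $\deg\pi_*\sL^n=-n^{g-1}(2+3+\cdots+n)$, so that $b_1=-1/2$ and $b_2=1$. Thus $-24\beta_1-12\beta_2$, which is the pullback of $12H_g-D_g$ on $\sK_g^{ss}$, has degree zero on this test configuration. This suggests that the contraction studied in \cite{SB2} corresponds to admitting cuspidal factors, but we do not prove that.

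\section{Perfect cones and convex functions}

Put $M=\Z^g$. The letter $v$ denotes a primitive element of $M^\vee$, taken up to sign, so that $v^2$ is a quadratic form on $M_\R$. The letter $Q$ denotes a positive definite form on $M_\R^\vee$ whose minimum on $M^\vee\setminus\{0\}$ is $1$, and $\Min(Q)=\{v:Q(v)=1\}$. The two kinds of form are paired by $\langle Q,v^2\rangle=Q(v)$.

The \emph{perfect cones} are $\{0\}$ and the cones $\sigma(Q)$ spanned by the $v^2$ with $v\in\Min(Q)$. By Voronoi's theorem \cite{AMRT} they form a fan, finite modulo $GL(M)$, whose support is the set of positive semi-definite forms with rational radical. Put $V(\sigma)=\{v:v^2\in\sigma\}$. Forms of rank $1$ are extremal among semi-definite forms, so $V(\sigma(Q))=\Min(Q)$. Define
$$\psi(q)=\min_Q\langle Q,q\rangle.$$
If $q\in\sigma(Q)$, then the minimum is attained at $Q$. So $\psi$ is linear on each perfect cone and $\psi(v^2)=1$; that is, $\psi$ is the support function of $D_g$.

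\begin{lemma}\label{LP}
Suppose that $q=\sum c_vv^2$ is a finite sum with $c_v\ge0$ and that $q$ lies in a perfect cone $\sigma$. Put $V=\{v:c_v>0\}$. Then $\sum c_v\le\psi(q)$, and the following are equivalent: $\sum c_v=\psi(q)$; $V\subseteq V(\sigma)$; $V\subseteq\Min(Q')$ for some $Q'$.
\end{lemma}

\begin{proof}
We can suppose that $\sigma=\sigma(Q)$. Then $\psi(q)=\sum c_vQ(v)$, which gives the inequality and the equivalence of the first two conditions. The second implies the third. The third gives $\sum c_v=\langle Q',q\rangle\ge\psi(q)$.
\end{proof}

A continuous function $\phi$ on $M_\R$ is \emph{quasi-periodic} if it is affine, with rational coefficients, on the cells of a locally finite $M$-periodic rational polyhedral paving, and $\phi-q_\phi/2$ is $M$-periodic for some quadratic form $q_\phi$. Here cells have dimension $g$, and faces of dimension $g-1$ are called \emph{walls}. A wall $F$ lies in a hyperplane $v_F=k$, and near its interior
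$$\phi=(\text{an affine function})+\ell_F\cdot(v_F-k)_+,$$
where $a_+=\max(a,0)$. Let $\vol(F)$ be the volume of the image of $F$ in $M_\R/M$, measured by the lattice $M\cap\ker v_F$. Summing over walls modulo $M$, put
$$c_v(\phi)=\sum_{v_F=v}\ell_F\vol(F),\qquad\delta(\phi)=\sum_vc_v(\phi).$$
These numbers are unchanged if the paving is refined, and they are linear in $\phi$. If $\phi$ is convex, then $c_v(\phi)\ge0$. In this case we always use the paving by maximal domains of linearity, and its set of normals is $V(\phi)=\{v:c_v(\phi)>0\}$.

\begin{lemma}\label{sum}
Suppose that $\phi$ is quasi-periodic and put $q=q_\phi$.
\begin{enumerate}
\item $q=\sum_vc_v(\phi)v^2$.
\item For sufficiently divisible $n$,
$$\sum_{x\in\frac1nM/M}(\phi-q/2)(x)=n^g\int_{M_\R/M}(\phi-q/2)-\frac{\delta(\phi)}{12}n^{g-2}+O(n^{g-3}).$$
\end{enumerate}
\end{lemma}

\begin{proof}
As a distribution on $M_\R/M$, the Hessian of $\phi-q/2$ is $\sum\ell_Fv_F^2\mu_F-q\,dx$, where $\mu_F$ is the lattice measure on $F$. Its integral is zero, and this is (1).

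For (2), let $\av$ denote the average over $\zeta\in[-\frac12,\frac12]^g$, and put $\epsilon(x)=\av\phi(x+\zeta/n)-\phi(x)$. The cubes of side $1/n$ centred at the points $x$ tile $M_\R/M$, so
\begin{equation}\label{error}
n^g\int(\phi-q/2)-\sum_x(\phi-q/2)(x)=\sum_x\epsilon(x)-\tfrac12n^{g-2}\av q(\zeta).
\end{equation}
If the cube at $x$ meets no wall, then $\epsilon(x)=0$. There are $O(n^{g-2})$ points within distance $O(1/n)$ of a face of codimension $2$, and each has $\epsilon(x)=O(1/n)$.

Next consider a wall $F\subseteq\{v=k\}$, where $nk\in\Z$. For each integer $j$ there are $n^{g-1}\vol(F)+O(n^{g-2})$ remaining points beside $F$ with $v(x)=k+j/n$. By the symmetry $\zeta\mapsto-\zeta$, each of them has
$$\epsilon(x)=\frac{\ell_F}n\av\big((j+v(\zeta))_+-j_+\big)=\frac{\ell_F}{2n}\av\big(|v(\zeta)|-|j|\big)_+.$$
Now $\frac12\sum_j(|a|-|j|)_+=h(a)$. Moreover, $h(a)-a^2/2$ has period $1$ and mean $1/12$, and $v(\zeta)$ is uniformly distributed modulo $1$. Therefore
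$$\sum_x\epsilon(x)=n^{g-2}\sum_vc_v(\phi)\Big(\tfrac12\av v(\zeta)^2+\tfrac1{12}\Big)+O(n^{g-3}).$$
By (1), the quadratic terms cancel the last term of (\ref{error}).
\end{proof}

Say that $\phi$ is \emph{integral} if $n\phi(x)\in\Z$ for all $n\ge1$ and $x\in\frac1nM$; equivalently, its affine pieces have integer coefficients. Let $N$ be the lattice of forms $x\mapsto{}^txBx$, where $B$ is a symmetric matrix with entries in $4\Z$.

For a finite set $V$ of vectors $v$, the \emph{$V$-paving} is the one cut out by the hyperplanes $v=j$ with $v\in V$ and $j\in\Z$. Let $\Lambda_V$ be the group of integral quasi-periodic functions that are affine on its cells and satisfy $\phi(0)=0$ and $q_\phi\in N$. Such a function is determined by the finitely many integers $\ell_F$, so $\Lambda_V$ is a lattice. Let $C_V\subseteq\Lambda_V\otimes\R$ be the cone of convex functions. A function is \emph{admissible} if it lies in $C_V\cap\Lambda_V$ for some $V$. It then lies in $C_{V(\phi)}$.

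\begin{lemma}\label{cone}
$C_V$ is a strictly convex rational polyhedral cone, and its interior consists of the functions whose paving is exactly the $V$-paving. The map $\phi\mapsto q_\phi$ sends $C_V$ onto $\sum_{v\in V}\R_{\ge0}v^2$, and sends no non-zero element of $C_V$ to zero.
\end{lemma}

\begin{proof}
$C_V$ is defined by the inequalities $\ell_F\ge0$. Given $c_v\ge0$, the function $\sum_Vc_v\,h\circ v$ lies in $C_V$, has $\ell_F=c_{v_F}$ and has quadratic part $\sum c_vv^2$. The rest follows from Lemma \ref{sum}(1).
\end{proof}

\section{The structure of the degenerations}

Let $Y$ be the perfect compactification of the level $4$ moduli space $Y^\circ=A_{g;4}$. It is a normal projective variety, and $A_g^P=Y/G$, where $G=Sp_{2g}(\Z/4)$.

Put $T_N=N_\C/N$. For a perfect cone $\sigma$, let $\bT_\sigma$ be the corresponding affine embedding of $T_N$. By construction \cite{AMRT,N}, each $y\in Y$ has an analytic neighbourhood $U$ that is identified with an open subset of some $\bT_\sigma$, with $y$ in the closed orbit. On $U^\circ=U\cap Y^\circ$ the identification is given by the period matrix $\tau$ modulo $N$.

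Over $U^\circ$ the universal triple is $\C^g/(\Z^g+\tau\Z^g)$ with the divisor $\Theta$ of Riemann's theta function $\theta(\tau,z)$. Write $e(a)=\exp(2\pi ia)$ and $\tau[u]={}^tu\tau u$. For $x\in\frac1nM$ put
$$\vartheta_{x,n}=\theta(\tau,z)^{-n}\sum_{u\in x+M}e\Big(\frac n2\big(\tau[u]-\tau[x]\big)+n\,u\cdot z\Big).$$
These functions are single-valued over $U^\circ$ and meromorphic along the boundary. As $x$ runs over representatives of $\frac1nM/M$ they form a basis of $\pi_*\sO(n\Theta)$ \cite{I}.

Suppose that $S$ maps to $Y$ and that the inverse image $S^\circ$ of $Y^\circ$ is schematically dense. A \emph{model} over $S$ is an object of $\sC_g(S)$ whose restriction to $S^\circ$ is identified with the pullback of the universal triple. A model has no automorphisms. It is determined by the extensions $\pi_*L^{[n]}$ of the bundles $\pi_*\sO(n\Theta)$, since $X=\Proj\bigoplus\pi_*L^{[n]}$.

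An \emph{arc} is a germ of holomorphic disc, with coordinate $t$, whose punctured disc lies over $Y^\circ$. On an arc in $U$ we have $\tau=q\log t/2\pi i+\tau_0(t)$, where $\tau_0$ is holomorphic and $q\in\sigma\cap N$. We call $q$ the \emph{monodromy form}. The order of $D_g$ along the arc is $\psi(q)$. Let $\bM$ be the quotient of $M$ by the radical of $q$, and let $r$ be its rank.

Suppose that $\phi$ is convex, integral and quasi-periodic with $q_\phi=q$. Then $\phi$ descends to $\bM_\R$, and each cell $\Pi$ is the inverse image of a polytope $\overline\Pi$. Put
$$\Gamma_n(\phi)=\bigoplus_{x\in\frac1nM/M}\C\{t\}\cdot t^{n\phi(x)}\vartheta_{x,n},\qquad X_\phi=\Proj\bigoplus_{n\ge0}\Gamma_n(\phi),$$
where $\Gamma_0=\C\{t\}$. The summands do not depend on the choice of representatives. For $w\in\bM^\vee$ the formula
$$\nu_w\Big(\sum_{k\in M}a_k(t)e(k\cdot z)\Big)=\min_k\big(\ord a_k+w(k)\big),$$
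applied to quotients of theta series, defines a valuation of the function field of the generic fibre.

The scheme $X_\phi$ is Mumford's degeneration. Analytically it is the quotient, by a free action of $\bM$, of a bundle over a family of abelian $(g-r)$-folds whose fibre is the toric degeneration defined by $\phi$. We recall what we need; see \cite{M}, \cite[Ch.~III]{FC}, \cite{N,AN}, \cite[\S5]{A} and the survey \cite{EGS}.

\begin{theorem}[Mumford's construction]\label{mumford}\leavevmode
\begin{enumerate}
\item $X_\phi$ is normal, flat and projective over the arc, and its special fibre $X_0$ is reduced. The pair $(X_\phi,X_0)$ is toroidal and $K_{X_\phi}+X_0\sim0$. Its log canonical places $\nu$ with $\nu(t)=1$ are the $\nu_w$.
\item $L=\sO(1)$ is locally the sheaf of the $\Q$-Cartier toric Weil divisor defined by $\phi$. We have $L^{[n]}=\sO(n)$ and $H^0(L^{[n]})=\Gamma_n(\phi)$.
\item The strata of $X_0$ correspond to the faces of the paving modulo $M$. The normalized closure $X_\Pi$ of the stratum of a face $\Pi$ is a bundle over an abelian $(g-r)$-fold whose fibre is the toric variety of $\overline\Pi$. If $\Pi$ is a cell, then the conductor on $X_\Pi$ is the toric boundary $\partial X_\Pi$, and $K_{X_\Pi}+\partial X_\Pi\sim0$.
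\item For sufficiently divisible $n$, the weight spaces of $H^0(X_\Pi,L^{[n]})$ are indexed by the points $u\in\overline\Pi\cap\frac1n\bM$. The space indexed by $u$ has a basis labelled by those $x\in\frac1nM/M$ that map to $u$ modulo $\bM$. The section $t^{n\phi(x)}\vartheta_{x,n}$ restricts to the sum of the basis vectors with label $x$.
\end{enumerate}
\end{theorem}

At a general point of the stratum of a wall $F$, the local equation of $X_\phi$ is $z_1z_2=t^{\ell_F}$. So $(g-1)!\,\delta(\phi)$ is the degree of the double locus of $X_0$, counted with these multiplicities.

The next statement is probably known to experts.

\begin{proposition}\label{arc}
The models over an arc with monodromy form $q$ are exactly the $X_\phi$ with $\phi$ admissible and $q_\phi=q$. In particular, if $q=0$, then the only model is the smooth one.
\end{proposition}

\begin{proof}
We first decide when $X_\phi$ is a model. By Theorem \ref{mumford}(1), $X_0$ is Gorenstein and slc, and the dualizing sheaf is trivial. The sheaves $L^{[n]}$ belong to $\Q$-Cartier toric divisors, so they are Cohen--Macaulay, and so are their restrictions to $X_0$. The section $\vartheta_{0,1}=1$ generates $\Gamma_1(\phi)$ if and only if $\phi(0)=0$.

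It remains to consider the generic point of the stratum of a wall $F$. There $L$ is invertible if and only if it is generated by a monomial $t^ae(u\cdot z)$ with $u\in M$. This means that the affine pieces of $\phi$ on the two sides of $F$ both take the value $a$ at $u$. Such $a$ and $u$ exist exactly when the hyperplane of $F$ meets $M$. So $X_\phi$ is a model if and only if $\phi$ is admissible.

Now let $(X,L,\theta)$ be any model. Then $X$ is normal, $K_X+X_0\sim0$, and $(X,X_0)$ is log canonical by inversion of adjunction \cite{Ka}. Compare it with $X'=X_{\phi'}$, where $\phi'(x)=\frac12\max_{m\in M}(q(x)-q(x+m))$. Generators of the two log canonical bundles differ by a unit times $t^a$, so the two log discrepancies of a valuation $\nu$ differ by $a\nu(t)$. Each pair is log canonical and has a place of log discrepancy zero with $\nu(t)>0$. Hence $a=0$.

It follows that the components $E_i$ of $X_0$ are log canonical places of $(X',X_0')$. As $X_0$ is reduced, they are valuations $\nu_{w_i}$. Write $L=\sO(\Theta+\sum d_iE_i)$. A section $\alpha=\sum_x\alpha_x(t)\vartheta_{x,n}$ on the generic fibre lies in $H^0(L^{[n]})$ if and only if $\nu_{w_i}(\alpha)\ge-nd_i$ for all $i$. The series $\theta^n\vartheta_{x,n}$ have no monomial in common. So, with $k_i=\nu_{w_i}(\theta(\tau,z))-d_i$, the condition is that $\ord\alpha_x\ge n\phi(x)$ for all $x$, where
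$$\phi(x)=\max_{i,\ m\in M}\Big(k_i-w_i(x+m)+\tfrac12q(x)-\tfrac12q(x+m)\Big).$$
This is a locally finite maximum of affine functions with integer coefficients, and $\phi-q/2$ is periodic. So $H^0(L^{[n]})=\Gamma_n(\phi)$ for all $n$, and $X=X_\phi$.
\end{proof}

We now pass to more parameters. Fix $y$, $U$ and $\sigma$ as above, and let $R$ be the analytic local ring of $Y$ at $y$. The morphisms from $\Spec R$ to $Y$ and to $\bT_\sigma$ are regular, so base change along them preserves normality.

By a \emph{base} we mean a normal $R$-scheme $S$ of finite type in which $S^\circ$ is dense. A base, together with a model over it, spreads out to a complex space over a small neighbourhood of $y$. Arcs in $S$ are taken in this space. The complement of $S^\circ$ is a union of prime divisors $\xi$, and we write $q_\xi\in\sigma\cap N$ for the monodromy form of an arc transverse to $\xi$ at a general point.

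\begin{proposition}\label{family}
Let $S$ be a base.
\begin{enumerate}
\item For every model over $S$ there are admissible functions $\phi_\xi$, with quadratic parts $q_\xi$, such that the divisors $E_{x,n}=\sum_\xi n\phi_\xi(x)\xi$ are Cartier and
\begin{equation}\label{lattice}
\pi_*L^{[n]}=\bigoplus_{x\in\frac1nM/M}\sO_S(-E_{x,n})\,\vartheta_{x,n}.
\end{equation}
The functions $\phi_\xi$ determine the model.
\item Suppose that $S$ is affine and that a torus acts on $S$ over $R$, with a ring of invariants that is finite over $R$. Then every collection of admissible functions $\phi_\xi$ with quadratic parts $q_\xi$, for which all the $E_{x,n}$ are Cartier, comes from a model. This model is equivariant.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Over $S^\circ$, the projection onto the line spanned by $\vartheta_{x,n}$ is an endomorphism of $\pi_*L^{[n]}$. By Proposition \ref{arc} it has no pole along any arc, so it is regular on the normal scheme $S$. Hence (\ref{lattice}) holds for some Cartier divisors $E_{x,n}$ supported on the boundary. Their multiplicities along $\xi$ are given by the function $\phi_\xi$ of a transverse arc.

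(2) Put $V=\bigcup V(\phi_\xi)$ and $\Phi=\sum\phi_\xi\otimes\xi$. Every linear form on $\Lambda_V$ is a rational combination of evaluations at points, so its value on $\Phi$ is a $\Q$-Cartier divisor. Therefore $\Phi$ can be pulled back to any arc. The result is an integral function whose quadratic part is the monodromy form of the arc. It is convex, because the divisors $\ell_F(\Phi)$ are effective. So it is admissible.

Let $\Gamma_n$ be the right-hand side of (\ref{lattice}). The structure constants for the multiplication in $\Gamma=\bigoplus\Gamma_n$ are regular on $S^\circ$ and have no pole along any arc. So $\Gamma$ is a sheaf of algebras.

Let $o$ be a closed point of $S$ over $y$, and choose an arc through $o$. This shows that the fibre of $\Gamma$ at $o$ is the graded ring of the special fibre of some model $X_\phi$, and so is finitely generated. By Nakayama's lemma, applied in each degree, $\Gamma\otimes\sO_{S,o}$ is finitely generated. On its $\Proj$ the sheaves $\sO(n)$ are flat and commute with base change, and on the closed fibre they are the $S_2$ sheaves $L^{[n]}$. So this $\Proj$ is a Koll\'ar family. Its closed and generic fibres satisfy the locally closed conditions (a) and (b), so it is a model over $\sO_{S,o}$. It extends to a model, with the functions $\phi_\xi$, over a neighbourhood of $o$.

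Local models with these functions glue, by uniqueness. The set of points near which none exists is closed and torus-invariant, so its image in $\Spec R$ is closed. This image does not contain $y$, so it is empty. Equivariance also follows from uniqueness.
\end{proof}

\section{The semistable locus}

Every $\C$-point of $\sK_g$ gives the special fibre of a model over an arc in $Y$. So the next theorem decides semistability for all of them.

\begin{theorem}\label{HM}
Let $X_\phi$ be a model over an arc with monodromy form $q$. The following are equivalent.
\begin{enumerate}
\item The special fibre $(X_0,L)$ is semistable.
\item $V(\phi)\subseteq\Min(Q)$ for some $Q$.
\item $\delta(\phi)=\psi(q)$.
\end{enumerate}
In every case $\delta(\phi)\le\psi(q)$. After a finite base change, every arc has a model with semistable special fibre.
\end{theorem}

\begin{proof}
Lemmas \ref{LP} and \ref{sum}(1) give the inequality and the equivalence of (2) and (3).

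Write $q=\sum_{v\in V(\sigma)}c_vv^2$ with rational $c_v\ge0$. A base change of degree $d$ multiplies $q$, $\phi$ and the $c_v$ by $d$ and leaves $X_0$ unchanged. So we can assume that the $c_v$ are even integers. Then $\phi'=\sum c_v\,h\circ v$ is admissible and $\delta(\phi')=\psi(q)$. The last assertion will follow from this once the equivalence is proved.

Let $\alpha_{x,n}$ be the restriction of $t^{n\phi(x)}\vartheta_{x,n}$ to $X_0$, and let $f$ be a quasi-periodic function with $q_f=0$. Say that a test configuration over $\A^1=\Spec\C[s]$ \emph{has function $f$} if, for sufficiently divisible $n$, the sections $s^{nf(x)}\alpha_{x,n}$ form a basis of $\pi_*\sL^n$ over $\A^1$. In that case Lemma \ref{sum}(2) gives
$$\deg\pi_*\sL^n=-n\sum_xf(x)=-n^{g+1}\int f+\frac{\delta(f)}{12}n^{g-1}+O(n^{g-2}),$$
so that
\begin{equation}\label{weight}
b_1=0\quad\text{and}\quad b_2=\delta(f)/12.
\end{equation}

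\emph{Proof that} (1) \emph{implies} (3). We can assume that $q\ne0$. Consider the base
$$S=\Spec\C\{t\}[a,s]/(as-t),$$
on which $\GG_m$ acts with weights $-1$ on $a$ and $1$ on $s$. Assign $\phi$ to the divisor $a=0$ and $\phi'$ to the divisor $s=0$. Proposition \ref{family}(2) gives an equivariant model, for which $\pi_*L^{[n]}$ has the basis
$$a^{n\phi(x)}s^{n\phi'(x)}\vartheta_{x,n}=s^{n(\phi'-\phi)(x)}\cdot t^{n\phi(x)}\vartheta_{x,n}.$$
Over the arc $s=1$ this model is $X_\phi$. So its restriction to the line $a=0$ is a test configuration for $X_0$ with function $\phi'-\phi$. By (\ref{weight}), it has $b_1=0$ and $12b_2=\psi(q)-\delta(\phi)$. Semistability therefore forces (3).

\emph{Proof that} (2) \emph{implies} (1). Let $(\sZ,\sL)$ be any test configuration. Replace $\sZ$ by its integral closure in the complement of the special fibre $\sZ_0$. This adds to $\deg\pi_*\sL^n$ the Hilbert polynomial of a sheaf supported on $\sZ_0$, and so cannot decrease $(b_1,b_2)$ in the lexicographic order. Now $\sZ$ is normal at the generic points of $\sZ_0$. Moreover, a section of $\sL^n$ over $s\ne0$ extends to $\sZ$ if it extends to the normalization.

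The normalization is a disjoint union of test configurations $\sZ_\Pi$ for the $X_\Pi$, where $\Pi$ runs over the cells modulo $M$. In codimension $1$ the singularities of $\sZ$ are double normal crossings, and the conductor $\partial\sZ_\Pi$ is the closure of $\partial X_\Pi\times\GG_m$. The first two terms of the Riemann--Roch formula give
$$b_1=-\frac1{2\cdot g!}\sum_\Pi\big(K_{\sZ_\Pi/\PP^1}+\partial\sZ_\Pi\big)\cdot\sL^g.$$
Let $E$ be a component of the special fibre of $\sZ_\Pi$. Let $m_E\ge1$ be its multiplicity, and let $A(E)\ge0$ be its log discrepancy for the toroidal pair
$$\big(X_\Pi\times\A^1,\ \partial X_\Pi\times\A^1+X_\Pi\times\{0\}\big).$$
If $\Omega$ generates $K_{X_\Pi}+\partial X_\Pi$, then $\Omega\wedge ds$ has order $A(E)+m_E-1$ along $E$. So
$$K_{\sZ_\Pi/\PP^1}+\partial\sZ_\Pi\sim\sum_E\big(A(E)+m_E-1\big)E.$$
Since $\sL$ is ample on each $E$, it follows that $b_1\le0$.

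Suppose that $b_1=0$. Then every $E$ has $A(E)=0$ and $m_E=1$, and so is a toric valuation on which $s$ has order $1$. A section of $\sL^n$ over $X_\Pi\times\GG_m$ extends to $\sZ_\Pi$ if and only if its order along each $E$ is at least a fixed rational multiple of $n$. Hence there is a convex rational piecewise affine function $f_\Pi$ on $\overline\Pi$ with the following property: the section extends if and only if, for every $u$, its component of weight $u$ is divisible by $s^{nf_\Pi(u)}$. That is, $\sZ_\Pi$ is the toric test configuration defined by $f_\Pi$. We regard $f_\Pi$ as a function on $\Pi$, and define it on the translates of $\Pi$ by periodicity.

Suppose that $F$ is a common wall of $\Pi$ and $\Pi'$. The closures of $X_F\times\GG_m$ in $\sZ_\Pi$ and in $\sZ_{\Pi'}$ are the toric test configurations defined by $f_\Pi|_F$ and by $f_{\Pi'}|_F$. Both are normal and finite over $\sZ$, so both are the normalization of $\sZ$ in $X_F\times\GG_m$, polarized by the pullback of $\sL$. Hence $f_\Pi|_F=f_{\Pi'}|_F$. Any two cells that contain a given face are joined by a chain of walls that contain it. So the $f_\Pi$ define a continuous periodic function $f$. By Theorem \ref{mumford}(4), the test configuration $\sZ$ has function $f$.

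Take $Q$ as in (2). Lemma \ref{sum}(1) gives $\sum c_v(f)v^2=0$. Pairing this with $Q$ and using (\ref{weight}), we get
$$12b_2=\sum_vc_v(f)=\sum_vc_v(f)\big(1-Q(v)\big).$$
If $v\in V(\phi)$, then $Q(v)=1$. If $v\notin V(\phi)$, then $c_v(f)\ge0$, because $f$ is convex on every cell of $\phi$, while $Q(v)\ge1$. So $b_2\le0$.
\end{proof}

\begin{proposition}\label{classes}
Suppose that $S$ is a smooth variety with a morphism $p:S\to Y$ and a model. Then
$$p^*H_g=-2\beta_1\quad\text{and}\quad p^*D_g=12\beta_2+\Delta,$$
where $\Delta$ is an effective $\Q$-divisor whose support is the set of points with unstable fibre.
\end{proposition}

\begin{proof}
Put $k=(n^{g+1}-n^g)/2$ and
$$\eta_n=\Big(\bigwedge_xe\big(\tfrac n2\tau[x]\big)\vartheta_{x,n}\Big)\otimes(dz_1\wedge\cdots\wedge dz_g)^{-k}.$$
Each of the $n^g$ factors of the exterior product is a theta function of order $n$ divided by $\theta^n$, and so has weight $(1-n)/2$. By the transformation formula \cite{I}, $\eta_n$ is invariant under the level $4$ group up to roots of unity of bounded order. So a power of $\eta_n$ trivializes the corresponding power of $\det\pi_*L^{[n]}\otimes H_g^{-k}$ over $S^\circ$.

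The form $dz_1\wedge\cdots\wedge dz_g$ generates $H_g$ on each chart $U$. Apply Proposition \ref{family}(1) to $S\times_Y\Spec R$. It shows that $\eta_n$ has order $-d_\xi(n)$ along a boundary divisor $\xi$, where
$$d_\xi(n)=n\sum_{x\in\frac1nM/M}(\phi_\xi-q_\xi/2)(x).$$
Thus
\begin{equation}\label{det}
\det\pi_*L^{[n]}=\frac{n^{g+1}-n^g}2\,p^*H_g-\sum_\xi d_\xi(n)\,\xi.
\end{equation}
These classes lie in a finite-dimensional subspace of $\Pic(S)\otimes\Q$, so we can compare expansions in $n$. By Lemma \ref{sum}(2), $\beta_1=-\frac12p^*H_g$ and $12\beta_2=\sum\delta(\phi_\xi)\xi$. So we take
$$\Delta=\sum_\xi\big(\psi(q_\xi)-\delta(\phi_\xi)\big)\xi,$$
which is effective by Theorem \ref{HM}.

An arc that meets the local branches $\xi$ with multiplicities $a_\xi$ has function $\phi=\sum a_\xi\phi_\xi$, by (\ref{lattice}). Since $\delta$ is linear, and $\psi$ is linear on $\sigma$, the order of $\Delta$ along the arc is $\psi(q_\phi)-\delta(\phi)$. By Theorem \ref{HM}, this vanishes exactly when the special fibre is semistable.
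\end{proof}

Let $\sK_{g;4}$ be the normalization of $\sK_g$ in $Y^\circ$. It is finite over $\sC_g$. The group $G$ acts on it, and the morphism $\mu:\sK_{g;4}\to\sK_g$ satisfies $(\mu_*\sO)^G=\sO$.

\begin{corollary}\label{period}
The semistable points form open substacks $\sK_g^{ss}$ and $\sK_{g;4}^{ss}$. The period maps extend to morphisms $\sK^{ss}_{g;4}\to Y$ and $p:\sK_g^{ss}\to A_g^P$, and $p^{-1}(A_g)=\sA_g$.
\end{corollary}

\begin{proof}
Let $S\to\sK_{g;4}$ be a smooth morphism from a connected affine scheme, so that $S$ is a normal variety. Choose a projective resolution $\rho:S'\to S$ on which the period map becomes a morphism $p':S'\to Y$. By the case $q=0$ of Proposition \ref{arc}, the fibres over $p'^{-1}(Y^\circ)$ are abelian. So the family over $S'$ is a model.

By Proposition \ref{classes} the unstable locus is closed in $S'$. Since $\rho$ is proper and surjective, it is closed in $S$. Delete it. Then
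$$p'^*(aH_g-D_g)=\rho^*(-2a\beta_1-12\beta_2).$$
For large $a$ the class $aH_g-D_g$ is ample \cite{SB1}. So $p'$ contracts the fibres of $\rho$, which are connected and projective. As $S$ is normal, $p'$ descends to $S$.

These morphisms glue, since they agree on dense open sets and $Y$ is separated. Taking quotients by $G$ gives $p$. The last assertion is the case $q=0$ of Proposition \ref{arc} and Theorem \ref{HM}.
\end{proof}

\section{The moduli space}

Fix $y\in Y$, with $R$ and $\sigma$ as before. Put $\Lambda=\Lambda_{V(\sigma)}$ and $C=C_{V(\sigma)}$. Let $T_\Lambda$ be the torus with cocharacter lattice $\Lambda$, and let $\bT_C$ be its affine embedding defined by $C$. The map $\phi\mapsto q_\phi$ defines a toric morphism $\kappa:\bT_C\to\bT_\sigma$. Put
$$W=T_N\times\bT_C,$$
map $W$ to $\bT_\sigma$ by $(a,z)\mapsto a\kappa(z)$, and let $\gamma\in T_\Lambda$ act by $(a,z)\mapsto(a\kappa(\gamma)^{-1},\gamma z)$.

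The invariant monomials on $W$ correspond to the elements of $N^\vee$ that are non-negative on the image of $C$. By Lemma \ref{cone} this image is $\sigma$, so
\begin{equation}\label{quotient}
\bT_\sigma=\Spec\C[W]^{T_\Lambda}.
\end{equation}
By the same lemma, the inverse image of $T_N$ in $W$ is $T_N\times T_\Lambda$. Put $W_R=W\times_{\bT_\sigma}\Spec R$; this is a base.

\begin{proposition}\label{local}
$\sK^{ss}_{g;4}\times_Y\Spec R$ is isomorphic to the quotient stack $[W_R/T_\Lambda]$.
\end{proposition}

\begin{proof}
We describe the $R$-morphisms from a base $S$ to each side.

A morphism to the left-hand side gives a model over $S$ with semistable fibres. Conversely, such a model gives a morphism $S\to\sC_g$ together with a lifting of its restriction to $S^\circ$ to $\sK_{g;4}$. The lifting extends uniquely to $S$, because $S$ is normal and $\sK_{g;4}$ is finite over $\sC_g$.

A morphism to the right-hand side is given locally by a pair $(a,z)$ with $a\kappa(z)=\tau$, up to the action of $T_\Lambda(S)$. On $S^\circ$ the map $z$ takes values in $T_\Lambda$, so it has a divisor $\Phi=\sum\phi_\xi\otimes\xi$ with coefficients in $\Lambda$. This divisor determines $z$ up to a unique element of $T_\Lambda(S)$. Since $S$ is normal, a map $z:S^\circ\to T_\Lambda$ extends to $S\to\bT_C$ exactly when every $\phi_\xi$ lies in $C$. Similarly, $a=\tau\kappa(z)^{-1}$ extends to $S\to T_N$ exactly when every $\phi_\xi$ has quadratic part $q_\xi$. So the morphisms to the right-hand side are the collections
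\begin{equation}\label{data}
\phi_\xi\in C\cap\Lambda,\quad q_{\phi_\xi}=q_\xi,\quad\text{with $\lambda(\Phi)$ Cartier for all }\lambda\in\Lambda^\vee.
\end{equation}

Apply Proposition \ref{family}(2) to the tautological collection on $W_R$. This gives an equivariant model. The function of any arc in $W_R$ lies in $C$, so the fibres of the model are semistable, by Theorem \ref{HM}. We get a morphism
$$j:[W_R/T_\Lambda]\to\sK^{ss}_{g;4}\times_Y\Spec R.$$
By (\ref{lattice}), it sends a collection (\ref{data}) to a model whose functions are the given $\phi_\xi$.

Conversely, take a model over $S$ with semistable fibres, and let $\phi_\xi$ be its functions. Since $q_\xi\in\sigma$, Theorem \ref{HM} and Lemma \ref{LP} show that $V(\phi_\xi)\subseteq V(\sigma)$. So $\phi_\xi\in C\cap\Lambda$. By the definition of $\Lambda$, its dual is generated by the forms $\phi\mapsto n\phi(x)$ with $x\in\frac1nM$ and the forms $\phi\mapsto\chi(q_\phi)$ with $\chi\in N^\vee$. On $\Phi$ the former give the Cartier divisors $E_{x,n}$, and the latter give the divisors of the functions $e(\chi(\tau))$. So (\ref{data}) holds.

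A model is determined by its functions, so $j$ is bijective on morphisms from any base. Both stacks have smooth covers by bases, and the fibre products of the members of these covers are again bases. So the inverse bijections descend to an inverse of $j$.
\end{proof}

\begin{theorem}[= Theorem \ref{intro}]\label{main}\leavevmode
\begin{enumerate}
\item $\sK_g^{ss}$ is an open substack of $\sK_g$, is of finite type and contains $\sA_g$.
\item $p:\sK_g^{ss}\to A_g^P$ is a good moduli space.
\item $p^*H_g=-2\beta_1$ and $p^*D_g=12\beta_2$.
\item If $y$ lies in the stratum of the perfect cone $\sigma$, then the paving of the closed point of $p^{-1}(y)$ is the $V(\sigma)$-paving.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) By Corollary \ref{period}, only boundedness remains. The paving of a semistable $(X,L)$ is refined by some $V(\sigma)$-paving, and there are finitely many $\sigma$ modulo $GL(M)$. So the denominators of its vertices are bounded, and there is an integer $m$, depending only on $g$, such that $L^{[m]}$ is invertible.

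By effective freeness for slc varieties \cite{F2} we can assume that $L^{[m]}$ is generated by its sections. The sheaves $L^{[n]}$ with $n>0$ have no higher cohomology. So Castelnuovo--Mumford regularity shows that a fixed power of $L^{[m]}$ is very ample, and that $L$ has bounded regularity in the resulting embedding. The Hilbert polynomials of $\sO_X$ and of $L$ are fixed. Hence all the semistable triples occur in one family over a scheme of finite type, built from a Hilbert scheme and a Quot scheme. After stratifying this scheme we can assume that $L^{[1]},\ldots,L^{[m]}$ are flat and commute with base change. So the semistable triples lie in a quasi-compact open substack of $\sC_g$. Since $\sK_g$ is finite over $\sC_g$, this proves (1).

(2) By (1) the morphism $\sK_{g;4}^{ss}\to Y$ is quasi-compact, so its direct images commute with flat base change. The two conditions for a good moduli space can therefore be checked over the rings $R$. There they follow from Proposition \ref{local}, from (\ref{quotient}) and from the linear reductivity of $T_\Lambda$.

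To remove the level structure, note that $\mathcal F=(\mu_*\mu^*\mathcal F)^G$ for every quasi-coherent sheaf $\mathcal F$ on $\sK_g^{ss}$. Each of the functors $\mu^*$, $p_*\mu_*$ and $(\ )^G$ preserves surjections, so $p_*$ is exact. Also $p_*\sO=\sO_Y^G=\sO_{A_g^P}$.

(3) Formula (\ref{det}) records the divisor of the section $\eta_n$, a power of which is defined on all of $Y^\circ$. It is computed in codimension $1$, so it holds on the normal stack $\sK_{g;4}^{ss}$. There $\Delta=0$. Taking norms gives the result on $\sK_g^{ss}$.

(4) We can work at level $4$. Let $o$ be the fixed point of $\bT_C$. The set $T_N\times\{o\}$ is closed and invariant in $W$, and maps onto the closed orbit of $\bT_\sigma$. So it contains the unique closed $T_\Lambda$-orbit over $y$. The function of an arc centred on this orbit lies in the interior of $C$. Now apply Lemma \ref{cone}.
\end{proof}

\begin{corollary}
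If $g\ge12$, then the canonical model of $A_g$ is the good moduli space of $\sK_g^{ss}$. Its canonical class pulls back to $-2(g+1)\beta_1-12\beta_2$.
\end{corollary}

\begin{proof}
By \cite{SB1,AS} the canonical model is $A_g^P$, and its canonical class is $(g+1)H_g-D_g$.
\end{proof}

\begin{corollary}
Suppose that $g\ge2$. Every family in $\sC_g$ over a smooth projective curve whose general fibre is abelian satisfies
$$2\deg\beta_1+\deg\beta_2\le0.$$
If equality holds, then every fibre is semistable, and either the period map is constant or the general fibre has a principally polarized elliptic factor.
\end{corollary}

\begin{proof}
After a finite base change, Proposition \ref{classes} gives
$$-24\beta_1-12\beta_2=p^*(12H_g-D_g)+\Delta.$$
The class $12H_g-D_g$ is nef \cite{SB1}, and its exceptional locus is the closure of the locus of abelian varieties with an elliptic factor \cite{SB2}.
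\end{proof}

\end{document}
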